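\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Absolutely continuous spectrum with one derivative]{Absolutely continuous spectrum for quasiperiodic operators with Lipschitz and Zygmund potentials}
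\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for almost every frequency, one-dimensional quasiperiodic Schr\"odinger operators at small coupling have absolutely continuous spectrum of nearly full measure, as soon as the second differences of the potential are $O(t)$ in $L^p$ for some $p>1$. This covers all Lipschitz potentials and some nowhere differentiable ones. The statement fails for $p=1$, and it fails for Baire generic frequencies. The main tool is an estimate for twisted Birkhoff sums, obtained by averaging over the energy and made uniform in the phase by Koksma's inequality.
\end{abstract}
\maketitle

\section{Introduction and the main result}
The presence of absolutely continuous spectrum at small coupling is one of the oldest facts about the quasiperiodic operators
\begin{equation}\label{eq_h}
(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+f(x+n\alpha)\psi(n),\qquad x\in\T=\R/\Z,
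\end{equation}
on $\ell^2(\Z)$. For analytic $f$ and Diophantine $\alpha$ it goes back to Dinaburg and Sinai \cite{DiS}, and the spectrum is in fact purely absolutely continuous \cite{El,BJ}. Avila, Fayad and Krikorian \cite{AFK} showed that no arithmetic condition is needed for its existence. Analyticity can be replaced by high finite smoothness: see Cai \cite{Cai} for Diophantine frequencies, and Argentieri and Fayad \cite{AF} for all irrational ones.

Some regularity is necessary. There is no absolutely continuous spectrum if $f$ is a nonconstant step function \cite{Ko} or, more generally, has an isolated jump \cite{DK}. Avila and Damanik \cite{AD} proved the same for generic continuous $f$, and asked how little regularity suffices at small coupling. To our knowledge, the question has been open for Lipschitz $f$, and even for $f\in C^1$.

One derivative is a borderline for perturbation theory. The part of a Lipschitz function living at frequencies of order $N$ has size $1/N$, and so do the small divisors that it meets. Hence the usual estimates give corrections that do not decay from one scale to the next. A similar obstacle arises in Gordon's argument \cite{Go} for absence of eigenvalues. There, Jitomirskaya and Kachkovskiy \cite{JK} dispensed with any modulus of continuity by measuring the potential through its variation, and then recovering bounds uniform in the phase from Koksma's inequality. In this paper we combine their idea with an average over the energy, and settle the question of Avila and Damanik on the existence of absolutely continuous spectrum at the level of one derivative.

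Let
$$
S^{f,E}(x):=\begin{pmatrix}E-f(x)&-1\\1&0\end{pmatrix},\qquad S_n^{f,E}(x):=S^{f,E}(x+(n-1)\alpha)\cdots S^{f,E}(x),
$$
let $L(E)$ be the corresponding Lyapunov exponent, and put
$$
\B(\alpha,f):=\Big\{E\in\R\colon \sup_{n\ge1}\,\sup_{x\in\T}\|S_n^{f,E}(x)\|<\infty\Big\}\subset\{E\colon L(E)=0\}.
$$
By subordinacy theory \cite{GP,Si}, for every $x$ the singular spectral measures of $H(x)$ give zero weight to $\B(\alpha,f)$, and almost every point of $\B(\alpha,f)$ belongs to the essential support of the absolutely continuous spectrum.

For continuous $f\colon\T\to\R$ and $1\le p\le\infty$, define
\begin{equation}\label{eq_norm}
\|f\|_{(p)}:=\sup|f|+\sup_{t>0}\frac1t\,\big\|f(\cdot+t)-2f+f(\cdot-t)\big\|_{L^p(\T)}.
\end{equation}
Finiteness of $\|f\|_{(p)}$ means that $f$ is in the Besov space $B^1_{p,\infty}$. For $p=\infty$ this is the Zygmund class, and for $p=1$ it contains the continuous functions of bounded variation. We will assume that the partial quotients $a_1,a_2,\ldots$ of the irrational number $\alpha$ satisfy
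\begin{equation}\label{eq_arith}
\sup_{n\ge1}\frac1n\sum_{k=1}^n\log^2(2a_k)<\infty.
\end{equation}
This holds for all $\alpha$ of bounded type and, by the ergodic theorem for the Gauss map, for almost every $\alpha$.

\begin{theorem}\label{th_main}
Let $1<p\le\infty$, and let $\alpha$ satisfy \eqref{eq_arith}. For every $\eta>0$ there is $\ep=\ep(p,\alpha,\eta)>0$ such that
$$
\|f\|_{(p)}\le\ep\quad\Longrightarrow\quad |\B(\alpha,f)|>4-\eta.
$$
In particular, for every $x$ the operator $H(x)$ has absolutely continuous spectrum of measure greater than $4-\eta$.
\end{theorem}
Two special cases deserve to be stated separately.
\begin{cor}
Let $\alpha$ satisfy \eqref{eq_arith}, and let $v$ be Lipschitz, or absolutely continuous with $v'\in L^p(\T)$ for some $p>1$. Then the conclusion of Theorem $\ref{th_main}$ holds for $f=\lambda v$ with $|\lambda|$ small enough.
\end{cor}
\begin{cor}
The same is true for the nowhere differentiable Weierstrass function $v(x)=\sum_{n\ge0}2^{-n}\cos(2^{n+1}\pi x)$, which belongs to the Zygmund class \cite{Zy}.
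\end{cor}

The range of $p$ is optimal. Moreover, unlike in \cite{AFK,AF}, an arithmetic condition cannot be avoided. Let $X$ be the closure of the real trigonometric polynomials in the norm $\|\cdot\|_{(\infty)}$.
\begin{theorem}\label{th_sharp}
\begin{enumerate}[\rm(a)]
\item For every irrational $\alpha$ and all $\ep,\eta>0$, there is $f\in C^\infty(\T)$ with $\|f\|_{(1)}<\ep$ and $|\{E\colon L(E)=0\}|<\eta$.
\item For Baire generic $\alpha$ and Baire generic $f\in X$, one has $L(E)>0$ for almost every $E$.
\end{enumerate}
\end{theorem}
We make no claim about the spectral type outside $\B(\alpha,f)$, about H\"older exponents below one, or about the optimality of \eqref{eq_arith}.

In the proof of Theorem \ref{th_main}, the energy is revealed at random, one scale at a time. At each scale we control how the approximate Bloch waves resonate with every part of $f$ that has not been used yet. Averaging over the energy makes these resonances decay in $L^p(dx)$, and Koksma's inequality turns this into decay for all $x$. A single step may increase the error, but a fractional moment of the error contracts.

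Besides \cite{JK}, several ingredients have predecessors. Lemma \ref{lem_gordon} is a version of the ``cheap trick'' of \cite{FK,AFK}, and the approximation by analytic functions is Moser's. Orthogonality in the energy is a standard tool for decaying potentials \cite{CK}, and fractional moments are familiar from \cite{AM}. An $L^p$ condition plays a similar borderline role for circle diffeomorphisms \cite{KO}.

\section{Some preliminaries: discrepancy, approximation, and local coordinates}
Until the end of Section \ref{sec_iter} we assume, as we may, that $1<p\le2$ and $0<\eta<1$, and we put $\gamma:=1-1/p\in(0,1/2]$. The letter $C$ denotes constants depending only on $p$ and $\eta$.

\subsection{Koksma's inequality in a strip}
The continued fraction denominators $q_n$ of $\alpha$ will simply be called \emph{denominators}. We have $q_0=1$ and
$$
q_{n+k}\ge2^{(k-1)/2}q_n,\qquad q_n\le2a_nq_{n-1},\qquad \dist(q_n\alpha,\Z)<1/q_{n+1}.
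$$
Write $\Sigma_kh(x):=\sum_{i=0}^{k-1}h(x+i\alpha)$. For a denominator $q$, the points $k\alpha$ with $0\le k<q$ are $2/q$-dense in $\T$, and Koksma's inequality \cite{KN} gives
\begin{equation}\label{eq_koksma}
\Big|\Sigma_qh(x)-q\int_\T h\Big|\le2\var h .
\end{equation}

Let $0<\sigma\le1$. A scalar, vector or matrix function has \emph{width} $\sigma$ if it is $1$-periodic, continuous for $|\im x|\le\sigma$, holomorphic for $|\im x|<\sigma$, and real on $\R$. For such a function, put
$$
|G|_\sigma:=\sup_{|\im x|\le\sigma}|G(x)|,\qquad \|G\|_{p,\sigma}:=\Big(\int_0^1|G(x+i\sigma)|^p\,dx\Big)^{1/p},\qquad \|G\|_\sigma:=\|G\|_{1,\sigma}.
$$
All norms on the target spaces will be invariant under complex conjugation. Hence, by subharmonicity, these quantities are non-decreasing in $\sigma$. Cauchy's formula gives
\begin{equation}\label{eq_cauchy}
\|G'\|_{\sigma'}\le\frac{\|G\|_\sigma}{\sigma-\sigma'}\quad(\sigma'<\sigma),\qquad |G|_{\sigma/2}\le\|G\|_{\sigma/2}+\|G'\|_{\sigma/2}\le\frac3\sigma\|G\|_\sigma .
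\end{equation}

\begin{lemma}\label{lem_koksma}
Let $G$ have width $\sigma$, and let $q\ge1/\sigma$ be a denominator. Then
$$
\sum_{k=0}^{n-1}|G(x+k\alpha)|\le5(n+q)\|G\|_\sigma\qquad\text{for }|\im x|\le\sigma/2 .
$$
\end{lemma}
\begin{proof}
On the horizontal line through $x$, the variation of $|G|$ is at most $2\|G\|_\sigma/\sigma\le 2q\|G\|_\sigma$. Apply \eqref{eq_koksma} to $\lceil n/q\rceil$ blocks of length $q$.
\end{proof}

\subsection{Dyadic approximation}
Let $\|f\|_{(p)}\le\ep$. Fix a real even Schwartz function $\Phi$ with $\int\Phi=1$ whose Fourier transform is supported in $[-1,1]$, and let
$$
f^{(i)}(x):=\int_\R f(x+2^{-i}u)\Phi(u)\,du,\qquad h_i:=f^{(i)}-f^{(i-1)}.
$$
These are trigonometric polynomials of degree at most $2^i$, and $f^{(i)}\to f$ uniformly. Since $\Phi$ is even, \eqref{eq_norm} gives $\|f-f^{(i)}\|_{L^p}\le C\ep2^{-i}$. The inequalities of Bernstein and Nikolskii then yield
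\begin{equation}\label{eq_pieces}
\|h_i\|_{p,\sigma}\le C\ep2^{-i},\qquad |h_i|_\sigma\le C\ep2^{-i\gamma},\qquad |f^{(i)}|_\sigma\le C\ep\qquad\text{for }\sigma\le4\cdot2^{-i}.
\end{equation}

\subsection{Local coordinates}
Let $J:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $R_\phi:=e^{\phi J}$. Let $\fp$ be the space of complex symmetric traceless $2\times2$ matrices with the Hilbert--Schmidt norm, so that $\mathfrak{sl}_2=\C J\oplus\fp$. Elements of $\fp$ anticommute with $J$. Left multiplication by $R_\phi$ preserves $\fp$ and has norm $e^{|\im\phi|}$, and
\begin{equation}\label{eq_twist}
R_{-\phi}YR_\phi=R_{-2\phi}Y\qquad\text{for }Y\in\fp .
\end{equation}
The map $(\chi,P)\mapsto R_\chi e^P$ gives holomorphic coordinates on $\mathrm{SL}(2,\C)$ near the identity, with $(\chi,P)\in\C\times\fp$. Real matrices have real coordinates.

\begin{lemma}\label{lem_coord}
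\begin{enumerate}[\rm(a)]
\item Let $F,U\in\fp$ and $w,\nu\in\C$, with $|\nu|+|U|\le C$ and $|F|+|w|$ small. Then $e^Fe^{w(\nu J+U)}=R_\chi e^G$, where
$$|\chi-w\nu|+|G-F-wU|\le C|w|(|w|+|F|).$$
\item Let $Y,Z,G\in\fp$ have norms at most $\mu$, with $\mu$ small. Then $e^{-Y-Z}e^Ge^Y=R_{\chi}e^P$, where
$$|\chi|\le C\mu(|G|+|Z|),\qquad |P-G+Z|\le C\mu^2(|G|+|Z|).$$
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the errors are of second order in $(w,F)$ and vanish for $w=0$. In (b), conjugation by $J$ shows that $\chi$ is an even and $P$ is an odd function of $(Y,Z,G)$. Both vanish for $Z=G=0$, and the linear part of $P$ is $G-Z$.
\end{proof}

\section{Uniform upper bounds for twisted sums}
For a scalar function $\phi$ and a $\fp$-valued function $G$, define
$$
(T_\phi G)(x):=R_{-2\phi(x)}G(x+\alpha),\qquad \M_{\phi,n}G(x):=\max_{0\le k\le n}\Big|\sum_{i=0}^{k-1}T_\phi^iG(x)\Big|.
$$
The function $\M_{\phi,n}G$ is the $\ell^\infty$ norm of a holomorphic vector of partial sums, so the norms of Section 2 and Lemma \ref{lem_koksma} apply to it. Since $T_\phi^kG(x)=R_{-2\Sigma_k\phi(x)}G(x+k\alpha)$, the powers of $T_\phi$ are controlled by
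$$
\tau_\phi(n,\sigma):=\max\big\{e^{2|\im\Sigma_k\phi(x)|}\colon 0\le k\le n,\ |\im x|\le\sigma\big\}.
$$

\subsection{From the mean to every phase}
We begin with three elementary rules.
\begin{lemma}\label{lem_rules}
Let $\phi,\chi,G$ have width $\sigma$. The following hold for $|\im x|\le\sigma$.
\begin{enumerate}[\rm(a)]
\item $\M_{\phi+\chi,n}G(x)\le\big(1+2\Sigma_n|\chi|(x)\big)\,\tau_\chi(n,\sigma)\,\M_{\phi,n}G(x)$.
\item $\M_{\phi,n}G(x)\le\tau_\phi(n,\sigma)\sum_{0\le b\le n/N}\M_{\phi,N}G(x+bN\alpha)$.
\item $G=(T_\phi-1)Y+\widetilde G$, where $Y$ and $\widetilde G$ have width $\sigma$ and satisfy
$$|Y(x)|\le\M_{\phi,N}G(x),\qquad |\widetilde G(x)|\le N^{-1}\M_{\phi,N}G(x).$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), sum by parts in $\sum_iR_{-2\Sigma_i\chi}T_\phi^iG$. For (b), split the sum into blocks of length $N$. For (c), take $Y=-\frac1N\sum_{n=0}^{N-1}\sum_{k=0}^{n-1}T_\phi^kG$ and $\widetilde G=\frac1N\sum_{n=0}^{N-1}T_\phi^nG$.
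\end{proof}

The next lemma is where a bound in the mean becomes a bound at every phase. It is the counterpart of the uniform upper bound in \cite{JK}.
\begin{lemma}\label{lem_uniform}
Let $N'=KN$ be a denominator, with $K\ge4$. Let $\phi,G$ have width $4/N'$, and put $\tau=\tau_\phi(2N',4/N')$. Then
$$
|\M_{\phi,N}G|_{2/N'}\le CK\tau^2\,\|\M_{\phi,N}G\|_{4/N'} .
$$
\end{lemma}
\begin{proof}
For $0\le k<N'$ and $n\le N$ we have
$$
\sum_{i=0}^{n-1}T_\phi^iG(x)=R_{2\Sigma_k\phi(x-k\alpha)}\sum_{i=k}^{k+n-1}T_\phi^iG(x-k\alpha).
$$
Therefore $\M_{\phi,N}G(x)\le2\tau\M_{\phi,2N'}G(x-k\alpha)$. Average over $k$ and use Lemma \ref{lem_koksma} with $q=N'$. This gives the bound $C\tau\|\M_{\phi,2N'}G\|_{4/N'}$, and Lemma \ref{lem_rules}(b) finishes the proof.
\end{proof}

\subsection{Birkhoff sums of the rotation angle}
Call $\phi$ \emph{$(\delta,N)$-admissible} if it is a real constant plus a finite sum of functions $\varphi$, each having some width $\sigma=\sigma(\varphi)\in[1/N,1)$ and satisfying $\|\varphi\|_\sigma\le\delta\sigma$. We also require that each interval $(2^{-i-1},2^{-i}]$ contain at most three of these widths, counted with multiplicity. Write $\bar\phi:=\int_\T\phi$ and
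$$
\Lambda_n:=\sum_{i=1}^n2^{-(n-i)/4}\log(2a_i).
$$
\begin{lemma}\label{lem_angle}
Let $N=q_n$, let $\phi$ be $(\delta,N)$-admissible, and let $|\im x|\le1/(2N)$. Then, for every $k\ge0$ and every denominator $q\ge N$,
$$
|\im\Sigma_k\phi(x)|\le C\delta\Lambda_n(k+N)|\im x|,\qquad |\Sigma_q\phi(x)-q\bar\phi|\le C\delta\Lambda_n .
$$
\end{lemma}
\begin{proof}
Consider a summand $\varphi$ of width $\sigma$, with $q_{i-1}<1/\sigma\le q_i$. By \eqref{eq_cauchy}, $\|\varphi'\|_{\sigma/2}\le C\delta$ and $\|\varphi''\|_{\sigma/2}\le C\delta/\sigma$. Let $Q:=q_{\lfloor(n+i)/2\rfloor}$, and split $\Sigma_k\varphi'$ into blocks of length $Q$ and a remainder. Apply \eqref{eq_koksma} to $\varphi'$, which has mean zero, on each block, and to $|\varphi'|$ for the remainder. This gives
$$
|\Sigma_k\varphi'(x)|\le C\delta\Big(\frac{k}{Q\sigma}+Q\Big)\le C\delta(k+N)2^{-(n-i)/4}.
$$
At most $C\log(2a_i)$ summands correspond to a given $i$. Hence
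\begin{equation}\label{eq_der}
|\Sigma_k\phi'(x)|\le C\delta\Lambda_n(k+N),
\end{equation}
and integration in the vertical direction proves the first claim.

For the second claim, note that
$$
\Sigma_q\phi(x+k\alpha)-\Sigma_q\phi(x)=\Sigma_k\phi(x+q\alpha)-\Sigma_k\phi(x).
$$
For $k<q$ this is at most $C\delta\Lambda_n$ in absolute value, by \eqref{eq_der}. The points $x+k\alpha$, $k<q$, are $2/q$-dense on their horizontal line. So, again by \eqref{eq_der}, the oscillation of $\Sigma_q\phi$ on that line is at most $C\delta\Lambda_n$. Its mean there is $q\bar\phi$.
\end{proof}

\section{Two sources of cancellation}
In this section $N$ and $N'=KN$ are denominators, and $K\ge16$. When the length of a twisted sum grows from $N$ to $N'$, the trivial bound grows by the factor $K$. We describe two situations in which one can do better.

\subsection{Averaging over the energy}
The first estimate needs no smoothness of $G$ at the scale $1/N$. It is here that $p>1$ is essential.
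\begin{lemma}\label{lem_bessel}
Let $\phi,G$ have width $\sigma$, with $\tau_\phi(2N',\sigma)\le2$. Let $1/2\le\nu\le C$, and let $\lambda$ be uniformly distributed in $[-\nu/N,\nu/N]$. Then
$$
\E\,\|\M_{\phi-\lambda,N'}G\|_{p,\sigma}\le CK^{1-\gamma/2}\,\|\M_{\phi,N}G\|_{p,\sigma}.
$$
\end{lemma}
\begin{proof}
Fix $x$ with $\im x=\sigma$, and put $c_k:=T_\phi^kG(x)$, so that $T^k_{\phi-\lambda}G(x)=R_{2k\lambda}c_k$. For $0\le b\le K$ and $n\le N$, let
$$
C_{b,n}:=\sum_{k=0}^{n-1}c_{bN+k},\qquad M_b:=\M_{\phi,N}G(x+bN\alpha).
$$
Then $|C_{b,n}|\le2M_b$. Summation by parts shows that the sum of $R_{2k\lambda}c_k$ over the $b$-th block of length $N$ equals
$$
R_{2(N-1)\lambda}R_{2bN\lambda}C_{b,N}+\sum_{n=1}^{N-1}\big(R_{2(n-1)\lambda}-R_{2n\lambda}\big)R_{2bN\lambda}C_{b,n}.
$$
The coefficients in parentheses have norm at most $C/N$ and do not depend on $b$. In the same way, every initial part of the block sum is at most $CM_b$.

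The angle $2N\lambda$ has bounded density modulo $2\pi$. By Parseval's identity and $p\le2$, for any set $I$ of blocks,
$$
\Big(\E\Big|\sum_{b\in I}R_{2bN\lambda}C_{b,n}\Big|^2\Big)^{1/2}\le C\Big(\sum_{b\in I}M_b^2\Big)^{1/2}\le C\Big(\sum_{b\in I}M_b^p\Big)^{1/p}.
$$
Put $\mathsf m:=\|\M_{\phi,N}G\|_{p,\sigma}$. It follows that the sum of $R_{2k\lambda}c_k$ over all blocks of $I$ has norm at most $C|I|^{1/p}\mathsf m$ in $L^p$ with respect to $(x,\lambda)$.

Now divide the blocks into at most $C\sqrt K$ groups, each consisting of at most $\lceil\sqrt K\rceil$ consecutive blocks. Every partial sum consists of complete groups and an initial part of one more group. The sum of the absolute values over the complete groups has $L^p$ norm at most $CK^{1/2}K^{1/(2p)}\mathsf m$. The last part is at most $C\max_I\sum_{b\in I}M_b$, the maximum being over the groups. Bounding this maximum by the $\ell^p$ sum, we see that its $L^p$ norm is at most $CK^{1/(2p)}K^{1/2}\mathsf m$. Finally, $\frac12+\frac1{2p}=1-\frac\gamma2$.
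\end{proof}

\subsection{Gordon-type repetitions}
The second estimate applies to functions that are analytic at the scale $1/N$. Let $q$ be the largest denominator not exceeding $K^{1/4}N$. Then $q\ge N$ and $\dist(q\alpha,\Z)\le K^{-1/4}/N$.
\begin{lemma}\label{lem_gordon}
Let $\phi$ have width $1/(2N)$, and suppose that
$$
\tau_\phi\big(2N',\tfrac1{2N}\big)\le2,\qquad |\Sigma_q\phi-q\bar\phi|_{1/(2N)}\le K^{-1/4},\qquad |1-e^{2iq\bar\phi}|\ge K^{-1/16}.
$$
Let $G$ have width $\sigma\in\{\frac1{2N},\frac1{4N}\}$, and put $\rho:=|\M_{\phi,N}G|_\sigma$. Then $G=(T_\phi-1)Y+\widetilde G$, where $Y$ and $\widetilde G$ have width $\sigma/2$, and
$$
|Y|_{\sigma/2}\le CK^{5/16}\rho,\qquad |\widetilde G|_{\sigma/2}\le\frac{C\rho}{K^2N},\qquad |\M_{\phi,N'}G|_{\sigma/2}\le CK^{5/16}\rho .
$$
\end{lemma}
\begin{proof}
Write $T=T_\phi$. The last bound follows from the first two by telescoping. For these, Lemma \ref{lem_rules}(c) allows us to assume that $|G|_\sigma\le\rho/N$.

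Left multiplication by $\Theta:=R_{-2q\bar\phi}$ commutes with $T$, and $\|(1-\Theta)^{-1}\|\le K^{1/16}$. We have
$$
(T^q-\Theta)G(x)=\big(R_{-2\Sigma_q\phi(x)}-\Theta\big)G(x+q\alpha)+\Theta\big(G(x+q\alpha)-G(x)\big).
$$
Let $A:=(1-\Theta)^{-1}(T^q-\Theta)$. By Cauchy's estimate, each application of $A$ multiplies the supremum norm by at most $CK^{-3/16}$, at the cost of reducing the width by $\sigma/32$. Since $1-T^q=(1-\Theta)(1-A)$, we can take
$$
Y:=-\sum_{k=0}^{q-1}T^k(1-\Theta)^{-1}\sum_{r=0}^{15}A^rG,\qquad \widetilde G:=A^{16}G.
$$
Then $|Y|_{\sigma/2}\le CqK^{1/16}\rho/N\le CK^{5/16}\rho$ and $|\widetilde G|_{\sigma/2}\le CK^{-3}\rho/N$.
\end{proof}

\section{The iteration and proof of Theorem \ref{th_main}}\label{sec_iter}
\subsection{Scales and inductive assumptions}
Let $m\ge9$ be an integer, and put
$$
N_j:=q_{mj},\qquad K_j:=N_{j+1}/N_j,\qquad \Gamma_j:=\exp\big(2^{m/4}\Lambda_{m(j+1)}\big).
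$$
Then
\begin{equation}\label{eq_gamma}
16\le2^{(m-1)/2}\le K_j\le\Gamma_j,\qquad \max\{\Lambda_{mj},\Lambda_{m(j+1)}\}\le\log\Gamma_j .
\end{equation}
The sequence $\Lambda_n$ is the convolution of $\log(2a_n)$ with a summable sequence. Hence \eqref{eq_arith} gives a constant $A_0=A_0(\alpha,m)$ with
\begin{equation}\label{eq_average}
\sum_{j=0}^{n-1}\log^2\Gamma_j\le A_0n\qquad\text{for all }n\ge1 .
\end{equation}

We will choose $m$, a threshold $\bar\Gamma$, a starting index $j_0$, and $\ep$, in this order. The constants $C$ depend on none of them. Put $\delta:=2^{-j_0/4}$. In view of \eqref{eq_average}, we may take $j_0$ so large that
\begin{equation}\label{eq_small}
\delta\,\bar\Gamma^C\le1,\qquad \Gamma_j^C2^{-j}\le2^{-j/2}\quad\text{for }j\ge j_0,
\end{equation}
for each of the finitely many constants $C$ that appear below. We always assume $\bar\Gamma\ge16$, so that $C\delta\le1$ as well, and we take $C\ep\le\delta$. The step $j$ is called \emph{regular} if $\Gamma_j\le\bar\Gamma$.

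Let $f_j:=f^{(i)}$, where $i$ is the largest integer with $2^i\le N_j$. The difference $g_j:=f_{j+1}-f_j$ is the sum of the $h_i$ with $N_j<2^i\le N_{j+1}$. By \eqref{eq_pieces},
\begin{equation}\label{eq_g}
\|g_j\|_{p,4/N_{j+1}}\le C\ep/N_j,\qquad |g_j|_{4/N_{j+1}}\le C\ep N_j^{-\gamma}.
\end{equation}

Fix $E_*=2\cos\theta$ with $|E_*|\le2-\eta/4$ and $0<\theta<\pi$. Let
$$
B_*:=\frac1{\sqrt{\sin\theta}}\begin{pmatrix}\cos\theta&-\sin\theta\\1&0\end{pmatrix},\qquad \mathsf n:=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad \nu_*:=\frac1{2\sin\theta}.
$$
Then $B_*^{-1}S^{0,E_*}B_*=R_\theta$ and $B_*^{-1}\mathsf nB_*\in\nu_*J+\fp$. Note also that
$$
S^{f+g,E+t}=S^{f,E}e^{(g-t)\mathsf n}.
$$

A \emph{stage $j$}, where $j\ge j_0$, consists of an energy $E_j$ and functions $B_j$, $\phi_j$, $F_j$ of width $1/N_j$ with the following properties:
\begin{enumerate}[\rm(1)]
\item $B_j(x+\alpha)^{-1}S^{f_j,E_j}(x)B_j(x)=R_{\phi_j(x)}e^{F_j(x)}$, where $F_j$ is $\fp$-valued;
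\item $\phi_j$ is $(\delta,N_j)$-admissible;
\item $B_j=B_*e^{Y^{(j_0)}}\cdots e^{Y^{(j-1)}}$, where $Y^{(i)}$ is $\fp$-valued and $|Y^{(i)}|_{1/N_{i+1}}\le2^{-i/2}$.
\end{enumerate}
Write $B_j^{-1}\mathsf nB_j=\nu_jJ+U_j$ with $U_j\in\fp$. By (3),
\begin{equation}\label{eq_nu}
|U_j|_{1/N_j}\le C,\qquad |\nu_j-\nu_*|_{1/N_j}\le C\delta^2 .
\end{equation}
With $\M_j:=\M_{\phi_j,N_j}$, the quantities to be controlled are
\begin{align*}
\rho_j&:=N_j\|F_j\|_{1/N_j}+N_j^{-1}|\M_jU_j|_{1/(2N_j)}+N_j^{-\gamma/2},\\
d_{j,l}&:=\frac{N_l}{N_j}\,\|\M_j(g_lU_j)\|_{p,4/N_{l+1}},\qquad l\ge j .
\end{align*}
The first one measures the present error and the response to a change of energy. The second one measures the resonance with the future part $g_l$ of the potential. The stage is called \emph{good} if $\rho_j+d_{j,j}\le2^{-j}$.

\subsection{The inductive step}
\begin{prop}\label{prop_step}
Suppose that a good stage $j$ is given, and write $K=K_j$, $\Gamma=\Gamma_j$, $\rho=\rho_j$, $d=d_{j,j}$. For every $|t|\le1/N_j$ there is a stage $j+1$ with $E_{j+1}=E_j+t$, depending measurably on $t$ and on the given stage, such that for all $l\ge j+1$
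\begin{equation}\label{eq_crude}
\rho_{j+1}\le\Gamma^C(\rho+d),\qquad d_{j+1,l}\le\Gamma^Cd_{j,l}+\ep\Gamma^C(\rho+d).
\end{equation}
Suppose in addition that the step is regular and that $t$ is uniformly distributed in $[-1/N_j,1/N_j]$. Then
\begin{align}
\rho_{j+1}&\le CK\rho+\Gamma^Cd&&\text{for all }t,\label{eq_all}\\
\rho_{j+1}&\le CK^{-\gamma/2}\rho+\Gamma^Cd&&\text{with probability at least }1-CK^{-1/16},\label{eq_most}\\
\E\,d_{j+1,l}&\le CK^{-\gamma/2}d_{j,l}+\ep\Gamma^C(\rho+d).\label{eq_future}
\end{align}
\end{prop}
\begin{proof}
We drop the index $j$ from $N_j,B_j,\phi_j,F_j,\nu_j,U_j,g_j$, and write $N'=N_{j+1}$. Let
$$
\psi:=\phi-t\nu_*,\qquad T:=T_\psi,\qquad \M_{(n)}:=\M_{\psi,n}.
$$
Put $\tau:=2$ if the step is regular, and $\tau:=\Gamma$ otherwise. The function $\psi$ is admissible, so Lemma \ref{lem_angle}, \eqref{eq_gamma} and \eqref{eq_small} give
$$
\tau_\psi\big(N,\tfrac1{2N}\big)\le\tau,\qquad \tau_\psi\big(2N',\tfrac4{N'}\big)\le\tau .
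$$
In a regular step they also give the first two assumptions of Lemma \ref{lem_gordon} for $\psi$. We call $t$ \emph{nonresonant} if the step is regular and the third assumption holds as well. The angle $2q\bar\psi=2q\bar\phi-2q\nu_*t$ ranges over an interval of length at least $2$. Hence, in a regular step, $t$ is nonresonant with probability at least $1-CK^{-1/16}$.

\smallskip\noindent\emph{Step 1: the conjugation.}
Let $G_1:=F-tU$ and $G_2:=gU$. By Lemma \ref{lem_rules}(a), we have $\M_{(N)}\le C\M_j$ pointwise. Using Lemma \ref{lem_koksma} for $F$ and Lemma \ref{lem_uniform} for $G_2$, we obtain
$$
|\M_{(N)}U|_{1/(2N)}\le CN\rho,\qquad |\M_{(N)}G_1|_{1/(2N)}\le C\tau\rho,\qquad |\M_{(N)}G_2|_{2/N'}\le\Gamma^Cd .
$$
Decompose $G_i=(T-1)Y_i+\widetilde G_i$. We use Lemma \ref{lem_gordon} if $i=1$ and $t$ is nonresonant, and Lemma \ref{lem_rules}(c) in all other cases. Put $Y:=Y_1+Y_2$ and $B_{j+1}:=Be^Y$.

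In Steps 1 and 2, norms without a subscript refer to the width $1/N'$. In all cases,
\begin{equation}\label{eq_y}
|Y_2|+N|\widetilde G_2|\le\Gamma^Cd,\qquad |Y|+N|\widetilde G_1|\le\Gamma^C(\rho+d)\le2^{-j/2}.
\end{equation}
In particular, property (3) is preserved.

\smallskip\noindent\emph{Step 2: the new cocycle.}
Let $w:=g-t$. By \eqref{eq_g} and \eqref{eq_cauchy}, we have $\|w\|+\|F\|\le C/N$, $|w|\le CN^{-\gamma}\le C\rho^2$, and $|F|\le C\rho$. Lemma \ref{lem_coord}(a) gives
$$
B(x+\alpha)^{-1}S^{f_{j+1},E_{j+1}}(x)B(x)=R_\phi e^Fe^{w(\nu J+U)}=R_{\phi+\chi}e^G,
$$
where
\begin{equation}\label{eq_quad}
\|\chi-w\nu\|+\|G-G_1-G_2\|\le C\rho^2/N .
\end{equation}
The function $\phi+\chi-\psi=g\nu-t(\nu-\nu_*)+(\chi-w\nu)$ has supremum norm at most $C$ and, by \eqref{eq_nu}, satisfies $\|\phi+\chi-\psi\|\le C\delta/N$. Put $Z:=T_{\phi+\chi}Y-Y$. Then
$$
G-Z=(G-G_1-G_2)+\widetilde G_1+\widetilde G_2-(T_{\phi+\chi}-T)Y,
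$$
and therefore
$$
N\|G-Z\|\le N|\widetilde G_1|+\delta\Gamma^C\rho+\Gamma^Cd,\qquad \|G\|+\|Z\|\le C/N .
$$
Moreover, $\mu:=|Y|+|Z|+|G|\le\Gamma^C(\rho+d)$. By \eqref{eq_twist} and Lemma \ref{lem_coord}(b),
$$
e^{-Y(x+\alpha)}R_{\phi+\chi}e^Ge^Y=R_{\phi+\chi}e^{-Y-Z}e^Ge^Y=R_{\phi+\chi+\widetilde\chi}\,e^{F_{j+1}},
$$
where $\|\widetilde\chi\|\le C\mu/N$ and $\|F_{j+1}-G+Z\|\le C\mu^2/N$. This is property (1), with $\phi_{j+1}:=\phi+\chi+\widetilde\chi$. Since $\mu^2\le\delta(\rho+d)$ by \eqref{eq_small}, we get
\begin{equation}\label{eq_newf}
N'\|F_{j+1}\|\le N'|\widetilde G_1|+\delta\Gamma^C\rho+\Gamma^Cd .
\end{equation}

To check property (2), write
$$
\phi_{j+1}=\psi-t(\nu-\nu_*)+\sum_{N<2^i\le N'}h_i\nu+(\chi-w\nu+\widetilde\chi).
$$
Assign to the new summands the widths $1/N$, $2^{-i}$ and $1/N'$, respectively. They satisfy the required bounds by \eqref{eq_nu}, by \eqref{eq_pieces}, and by \eqref{eq_quad} and \eqref{eq_small}. Over the whole construction, each width $2^{-i}$ is assigned once and each width $1/N_j$ twice. So $\phi_{j+1}$ is $(\delta,N')$-admissible. We also see that $\|\phi_{j+1}-\psi\|\le C\delta/N$.

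\smallskip\noindent\emph{Step 3: the bounds on $\rho_{j+1}$.}
Let $|\im x|\le1/(2N')$. Lemma \ref{lem_koksma} gives $\Sigma_{N'}|\phi_{j+1}-\psi|(x)\le C\delta K$, and Lemma \ref{lem_angle} gives $\tau_{\phi_{j+1}}(N',\frac1{2N'})\le\tau$. Hence, by Lemma \ref{lem_rules}(a),
\begin{equation}\label{eq_compare}
\M_{j+1}\le\tau^3\M_{(N')}\qquad\text{pointwise for }|\im x|\le\tfrac1{2N'}.
\end{equation}
Next, $[J,Y]=2JY$ and $[U,Y]\in\C J$. Taking the $\fp$-part of $e^{-Y}(\nu J+U)e^Y$, we find
\begin{equation}\label{eq_newu}
U_{j+1}=U+2\nu_*JY+O(\delta|Y|).
\end{equation}
Left multiplication by $J$ commutes with $T$. Combining \eqref{eq_y} with \eqref{eq_newf}--\eqref{eq_newu}, we arrive at
$$
\rho_{j+1}\le N'|\widetilde G_1|+\frac{C\tau^3}{N'}\Big(|\M_{(N')}U|+|\M_{(N')}Y_1|\Big)+\big(K^{-\gamma/2}+\delta\Gamma^C\big)\rho+\Gamma^Cd,
$$
with supremum norms taken at the width $1/N'$. In a regular step, $\delta\Gamma^C\le1/K$ by \eqref{eq_small}.

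If $t$ is not nonresonant, Lemma \ref{lem_rules}(b) and (c) give
$$
N'|\widetilde G_1|\le C\tau K\rho,\qquad |\M_{(N')}U|+|\M_{(N')}Y_1|\le C\tau^2N'\rho .
$$
If $t$ is nonresonant, Lemma \ref{lem_gordon} gives $N'|\widetilde G_1|\le C\rho/K$ and $|\M_{(N')}U|\le CK^{5/16}N\rho$. It also gives $|Y_1|_{1/(4N)}\le CK^{5/16}\rho$, so that $|\M_{(N)}Y_1|_{1/(4N)}\le CK^{5/16}N\rho$. Applying the same lemma to $Y_1$, we get
$$
|\M_{(N')}Y_1|\le CK^{5/8}N\rho=CK^{-3/8}N'\rho .
$$
Since $\gamma/2\le1/4$, these estimates prove \eqref{eq_all}, \eqref{eq_most}, and the first bound in \eqref{eq_crude}.

\smallskip\noindent\emph{Step 4: the bounds on $d_{j+1,l}$.}
Let $\sigma:=4/N_{l+1}\le1/(2N')$. By \eqref{eq_g} and \eqref{eq_newu},
$$
\|\M_{(N')}(g_l(U_{j+1}-U))\|_{p,\sigma}\le C\tau N'\,\frac{\ep}{N_l}\,|Y|_{1/N'}.
$$
Together with \eqref{eq_compare} and \eqref{eq_y}, this yields
$$
d_{j+1,l}\le\tau^3\frac{N_l}{N'}\,\|\M_{(N')}(g_lU)\|_{p,\sigma}+\ep\Gamma^C(\rho+d).
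$$
By Lemma \ref{lem_rules}(a) and (b), the first term is at most $C\tau^4d_{j,l}$. This completes the proof of \eqref{eq_crude}. In a regular step, note that $\phi$ and $g_lU$ do not depend on $t$. Lemma \ref{lem_bessel} with $\lambda=\nu_*t$ then gives \eqref{eq_future}.
\end{proof}

\subsection{Proof of Theorem \ref{th_main}}
Start with $E_{j_0}:=E_*$ and $B_{j_0}:=B_*$. By \eqref{eq_pieces} and Lemma \ref{lem_coord}(a), property (1) holds with
$$
|\phi_{j_0}-\theta|_{1/N_{j_0}}+|F_{j_0}|_{1/N_{j_0}}\le C\ep .
$$
For small $\ep$ this is a stage $j_0$. The matrix $U_{j_0}$ is constant, and the partial sums of $\sum_kR_{-2k\theta}$ are bounded by $1/\sin\theta$. So Lemma \ref{lem_rules}(a) and \eqref{eq_g} give, for small $\ep$,
\begin{equation}\label{eq_start}
\rho_{j_0}\le CN_{j_0}^{-\gamma/2},\qquad d_{j_0,l}\le C\ep\quad\text{for all }l\ge j_0 .
\end{equation}

Let $t_j$, $j\ge j_0$, be independent, with $t_j$ uniformly distributed in $[-1/N_j,1/N_j]$. Apply Proposition \ref{prop_step} with $t=t_j$ for as long as the current stage is good. If a stage is not good, stop, and set all later $\rho_j$ and $d_{j,l}$ equal to zero. Let $\kappa:=1/32$ and
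$$
z_j:=\E\,\rho_j^\kappa+\sup_{l\ge j}\E\big(d_{j,l}/\sqrt\ep\big)^\kappa .
$$
Condition on the earlier variables, and use $(u+v)^\kappa\le u^\kappa+v^\kappa$ and Jensen's inequality. In a regular step, \eqref{eq_all}--\eqref{eq_future} give
$$
z_{j+1}\le C\Big(K_j^{-\gamma\kappa/2}+K_j^{\kappa-1/16}+\big(\sqrt\ep\,\bar\Gamma^C\big)^\kappa\Big)z_j .
$$
In any step, \eqref{eq_crude} gives $z_{j+1}\le\frac14\Gamma_j^{C_0}z_j$, with $C_0=C_0(p,\eta)$.

We now fix the parameters. First take $m$ large, using $K_j\ge2^{(m-1)/2}$ and $N_{j_0}\ge2^{(m-1)j_0/2}$. Then, once $\ep$ is small in terms of $\bar\Gamma$ and $j_0$, we have $z_{j+1}\le z_j/4$ in every regular step, and $z_{j_0}\le4^{-j_0}$ by \eqref{eq_start}. It follows from \eqref{eq_average} that
$$
z_n\le4^{-n}\exp\Big(C_0\sum_{j<n,\ \Gamma_j>\bar\Gamma}\log\Gamma_j\Big)\le4^{-n}\exp\Big(\frac{C_0A_0\,n}{\log\bar\Gamma}\Big).
$$
Choose $\bar\Gamma$ so large that the right-hand side is at most $2^{-n}$. By Markov's inequality, the probability that stage $j$ is reached but is not good is at most $2^{\kappa j}z_j\le2^{-j/2}$. Choose $j_0$ so that \eqref{eq_small} holds and $\sum_{j\ge j_0}2^{-j/2}<\eta/8$. Finally, choose $\ep$. None of these choices depends on $E_*$ or $f$.

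With probability greater than $1-\eta/8$, all stages are good. On this event, $E_j\to E_*+\xi$, where $\xi:=\sum_jt_j$. Uniformly on $\R$, we have $f_j\to f$, $F_j\to0$ by \eqref{eq_cauchy}, and $B_j\to B$ by property (3). Passing to the limit in property (1), we get
$$
B(x+\alpha)^{-1}S^{f,E_*+\xi}(x)B(x)\in\mathrm{SO}(2)\qquad\text{for all }x\in\T,
$$
with $B$ continuous. Hence $E_*+\xi\in\B(\alpha,f)$. The distribution of $\xi$ does not depend on $E_*$, so by Fubini's theorem
$$
|\B(\alpha,f)|\ge\int_{-2+\eta/4}^{2-\eta/4}\mathbb P\big(E_*+\xi\in\B(\alpha,f)\big)\,dE_*\ge\Big(4-\frac\eta2\Big)\Big(1-\frac\eta8\Big)>4-\eta .\qquad\qed
$$

\section{Semicontinuity and proof of Theorem \ref{th_sharp}}
For any $\alpha\in\T$, rational or not, let $\mu_{\alpha,f}$ be the average over $x$ of the spectral measures of $H(x)$ at $\delta_0$. By the Thouless formula, its logarithmic potential is the $x$-averaged Lyapunov exponent $L\ge0$. Put $\mathcal Z(\alpha,f):=|\{E\colon L(E)=0\}|$. For rational $\alpha$ and continuous $f$, the zero set of $L$ is $\bigcap_x\spec H(x)$.

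We use the following form of the semicontinuity results of \cite{La,AD}.
\begin{lemma}\label{lem_usc}
Let $\mu_n\to\mu$ weakly, where $\mu_n,\mu$ are probability measures on a fixed compact interval, with non-negative logarithmic potentials $L_n,L$. Then
$$\limsup_{n\to\infty}|\{L_n=0\}|\le|\{L=0\}|.$$
\end{lemma}
\begin{proof}
The map $E'\mapsto\log|\cdot-E'|$ is continuous into $L^1_{\rm loc}(\R)$, so $L_n\to L$ in $L^1_{\rm loc}(\R)$. All zero sets lie in a fixed bounded interval. Therefore $|\{L_n=0\}\cap\{L>s\}|\to0$ for each $s>0$. Now let $s\to0$.
\end{proof}
The moments of $\mu_{\alpha,f}$ are integrals of polynomials in finitely many of the functions $f(x+k\alpha)$. Thus $\mathcal Z$ is upper semicontinuous on $\T\times C(\T)$. For a reduced fraction $r/q$, the moments of the density of states of a single periodic operator are Riemann sums of these integrals. So, if $r/q\to\alpha$ with $q\to\infty$, and $f_q\to f$ uniformly, then
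\begin{equation}\label{eq_last}
\limsup_{q\to\infty}\,\sup_x|\spec H_{r/q,f_q}(x)|\le\mathcal Z(\alpha,f).
\end{equation}

\subsection{Proof of part (a)}
Let $f_0$ be $\ep/6$ times the indicator function of $[0,1/2)$. Kotani's theorem \cite{Ko} states that an aperiodic ergodic potential with finitely many values has $L(E)>0$ for almost every $E$. Hence $\mathcal Z(\alpha,f_0)=0$. The standard mollifications $f_n$ of $f_0$ satisfy
$$
\|f_n\|_{(1)}\le\sup|f_0|+2\var f_0<\ep .
$$
They converge to $f_0$ boundedly and almost everywhere, so $\mathcal Z(\alpha,f_n)\to0$ by Lemma \ref{lem_usc}.\qed

\subsection{Proof of part (b)}
It is enough to show that $\inf\mathcal Z=0$ on every nonempty open subset of $\T\times X$. Indeed, $\mathcal Z$ then vanishes on a residual set by semicontinuity, and the Kuratowski--Ulam theorem applies because $X$ is separable.

Denote by $[g]$ the second term of $\|g\|_{(\infty)}$ in \eqref{eq_norm}. Fix $\alpha_0$, a trigonometric polynomial $f_0$, and $s\in(0,1)$. Let $\mathcal U$ consist of the pairs $(\alpha,f_0+g)$, where $|\alpha-\alpha_0|<s$ and $g$ is a trigonometric polynomial with $\sup|g|<s$ and $[g]<s$. Suppose, for a contradiction, that $z:=\inf_{\mathcal U}\mathcal Z>0$. Choose $(\alpha,\tilde f)\in\mathcal U$ with $\mathcal Z(\alpha,\tilde f)<z+sz/42$.

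Take a reduced fraction $r/q$ close to $\alpha$, with $q$ large. The $q$-periodic potentials with all gaps open are dense (see, for example, \cite{Av}). So, by trigonometric interpolation, there is a trigonometric polynomial $f$, arbitrarily $C^2$-close to $\tilde f$, for which $H_{r/q,f}(0)$ has all gaps open. Let
$$
c(x):=c_0\cos(2\pi qx),\qquad c_0:=\frac{s}{13q}.
$$
The second difference of $c$, divided by $t$, is at most $\frac s{13}\min\{4\pi,4/(qt)\}$. The same quantity for $\tilde f-f_0$ is $O(t)$. Treating $t\le q^{-1/2}$ and $t>q^{-1/2}$ separately, we see that for large $q$ the pairs $(r/q,f)$ and $(r/q,f\pm c)$ belong to $\mathcal U$. By the definition of $z$ and by \eqref{eq_last},
\begin{equation}\label{eq_bands}
z\le|\spec H_{r/q,f}(x)|<z+sz/42\qquad\text{for all }x .
\end{equation}

Let $I_1(x),\ldots,I_q(x)$ be the bands of $H_{r/q,f}(x)$. Since $c$ is constant along the orbits of the rotation by $r/q$, the bands for $f\pm c$ are $I_k(x)\pm c(x)$. Two bands touch exactly when the periodic or the antiperiodic eigenvalue problem has a multiple eigenvalue. The corresponding discriminants are analytic in $x$ and do not vanish at $x=0$, so this happens for finitely many $x$. By connectedness, apart from finitely many exceptions, an energy that lies in $\spec H_{r/q,f\pm c}(x)$ for all $x$ lies in a band with the same index for all $x$. Taking $x=0$ and $x=1/(2q)$, we obtain
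$$
\mathcal Z(r/q,f\pm c)\le\sum_{k=1}^q|A_k^\pm|,\qquad A_k^\pm:=\big(I_k(0)\pm c_0\big)\cap\big(I_k(\tfrac1{2q})\mp c_0\big).
$$
Let $\ell_k:=|I_k(0)|$ and $\ell_k':=|I_k(\frac1{2q})|$. If both sets $A_k^\pm$ are nonempty, then $|A_k^+|+|A_k^-|\le\ell_k+\ell'_k-4c_0$. Otherwise, $|A_k^+|+|A_k^-|\le\ell_k'$. Each band has length at most $2\pi/q$ \cite{DeS}, and so $\min\{4c_0,\ell_k\}\ge s\ell_k/21$. Summing over $k$ and using \eqref{eq_bands}, we get
$$
2z\le\mathcal Z(r/q,f+c)+\mathcal Z(r/q,f-c)\le\sum_{k=1}^q\Big(\ell_k+\ell_k'-\frac{s\ell_k}{21}\Big)<2z .
$$
This contradiction completes the proof.\qed

\end{document}
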